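\documentclass[oneside]{amsart}
\usepackage{geometry,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\He}{\mathcal H}
\newcommand{\Li}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\Su}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}

\title{Convergence of the Canham--Helfrich flow in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the area and volume preserving gradient flow of the Canham--Helfrich energy exists for all time and converges smoothly for embedded surfaces of arbitrary genus, without symmetry, below an explicit energy threshold. For zero spontaneous curvature and isoperimetric ratio $\sigma\le(\pi/2-1)^3$, the threshold is $8\pi$ in every genus. Instead of a classification of Willmore surfaces of positive genus, we use a new sharp inequality for the Willmore energy, $\W\ge 8\pi-4\pi\sigma^{1/3}$. It is proved by counting the intersections of a surface with circles.
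\end{abstract}
\maketitle

\section{Introduction}

The Willmore energy of an immersion $f\colon\Sigma\to\R^3$ of a closed surface is
\[
\W(f)=\frac14\int_\Sigma H^2\dd\mu ,
\]
where $H$ is the sum of the principal curvatures. It is at least $4\pi$, and by the inequality of Li and Yau \cite{LY} every surface with $\W<8\pi$ is embedded. Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} showed that the same number governs the $L^2$-gradient flow: every sphere with $\W\le8\pi$ flows to a round one. Their argument ends with Bryant's classification of Willmore spheres \cite{Br}, and nothing comparable is known in positive genus. Convergence theorems with explicit energy bounds have therefore been confined to spheres and to tori with a continuous symmetry. We show that this restriction can be dropped for the flow that models cell membranes.

\subsection{The stationary Canham--Helfrich model}
In the model of Canham \cite{Ca} and Helfrich \cite{He}, a membrane with spontaneous curvature $c_0\in\R$ has energy
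\[
\He_{c_0}(f)=\frac14\int_\Sigma(H-c_0)^2\dd\mu .
\]
The sign is such that $H>0$ on round spheres. The area $\A=A_0$ and the enclosed volume $\V=V_0>0$ are prescribed. We fix $A_0,V_0,c_0$ and assume that
\[
\sigma:=36\pi V_0^2/A_0^3\in(0,1).
\]
Let $\Su_g$ be the set of smooth closed connected embedded surfaces of genus $g$ with this area and volume. Put $\eta_g:=\inf_{\Su_g}\He_{c_0}$. A critical point of $\He_{c_0}$ under the two constraints is called an \emph{equilibrium}.

Surfaces in $\Su_g$ can degenerate because two sheets touch. The Li--Yau inequality of Rupp and Scharrer \cite{RS} excludes this below the level
\[
\Omega:=\begin{cases}
4\pi+\sqrt{(4\pi)^2+\frac{|c_0|V_0}{2C_d^2A_0}}&\text{if }c_0<0,\\[1mm]
\max\big\{(\sqrt{8\pi}-\frac12c_0\sqrt{A_0})_+^2,\ 8\pi-6c_0(4\pi^2V_0)^{1/3}\big\}&\text{if }c_0\ge0,
\end{cases}
\]
see \cite[Definition 2.6]{RSS}. Here $C_d$ is the universal constant in the diameter bound \cite[Theorem 1.2]{Sch}. For $c_0=0$ we have $\Omega=8\pi$.

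In positive genus, handles can also shrink to a point. Let $\beta_h$ be the infimum of $\W$ over all closed orientable surfaces of genus $h$. Marques and Neves \cite{MN} proved that $\beta_h\ge\beta_1=2\pi^2$ for $h\ge1$. The level associated with the loss of handles is
\[
\Theta_g:=\min_{1\le h\le g}\big(\eta_{g-h}+\beta_h-4\pi\big),\qquad\Theta_0:=\infty .
\]
For $c_0=0$ such levels were introduced by Keller, Mondino and Rivi\`ere \cite{KMR} to prove the existence of minimizers.

\subsection{Dynamic approach and main results}
The \emph{Helfrich flow} is the evolution
\begin{equation}\label{flow}
\partial_tf=-\big(2\nabla\He_{c_0}(f)+\lambda_1\nabla\A(f)+\lambda_2\nabla\V(f)\big).
\end{equation}
The gradients are taken in $L^2(\mathrm d\mu)$, and $\lambda_1(t),\lambda_2(t)$ are chosen so that area and volume stay constant. Each embedding $f_0$ with image in $\Su_g$ generates a unique maximal solution on an interval $[0,T)$, see \cite{NY,RSS}. We call it \emph{convergent} if $T=\infty$, every $f(t)$ is an embedding, and $f(t)$ converges smoothly to an embedded equilibrium after orientation preserving reparametrization.

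\begin{theorem}\label{thm:main}
Let $\sigma_0:=(\pi/2-1)^3\approx0.186$. Let $g\ge0$ and $c_0\in\R$ be arbitrary, and let $f_0$ be an embedding with image in $\Su_g$. If
\begin{equation}\label{threshold}
\He_{c_0}(f_0)\le\Omega-4\pi\big(\sigma^{1/3}-\sigma_0^{1/3}\big)_+ ,
\end{equation}
then the Helfrich flow starting at $f_0$ is convergent.
\end{theorem}

For $c_0=0$ the condition reads
\[
\W(f_0)\le\min\big\{8\pi,\ 2\pi^2+4\pi(1-\sigma^{1/3})\big\}.
\]
Thus for $\sigma\le\sigma_0$ the constrained flow satisfies the $8\pi$ theorem of Kuwert and Sch\"atzle in every genus. Surfaces with $\W<8\pi$ exist for all $g$ and $\sigma$ \cite{Schy,KM}.

The next theorem covers the whole range up to $\Omega$. The only possible singularity is the collapse of handles, and a single surgery removes it.

\begin{theorem}\label{thm:alt}
Let $f_0$ be an embedding with image in $\Su_g$ and $\He_{c_0}(f_0)\le\Omega$. Suppose that its Helfrich flow is not convergent. Then there are times $s_j\to T$, points $p_j\in S_j:=f(s_j,\Sigma)$ and radii $\rho_j\to0$ with the following properties.
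\begin{enumerate}[(i)]
\item The surfaces $\rho_j^{-1}(S_j-p_j)$ converge smoothly on compact sets to a connected embedded Willmore surface $\hat S$ with one planar end. Its genus $h$ satisfies $1\le h\le g$, and $\W(\hat S)\ge\beta_h-4\pi$.
\item Replacing the part of $S_j$ in a shrinking neighborhood of $p_j$ by a disk, and applying a diffeomorphism of $\R^3$ that tends to the identity, one obtains $S_j''\in\Su_{g-h}$ with
\[
\He_{c_0}(S_j'')=\He_{c_0}(S_j)-\W(\hat S)+o(1).
\]
\item For large $j$, the Helfrich flow starting at $S_j''$ is convergent.
\end{enumerate}
This cannot happen, and so the flow of $f_0$ is convergent, in each of the following cases:
\begin{enumerate}[(a)]
\item $\He_{c_0}(f_0)\le\Theta_g$;
\item $f_0(\Sigma)$ is centrally symmetric, or is a torus of revolution.
\end{enumerate}
\end{theorem}

Condition (a) follows from \eqref{threshold}. For small $|c_0|$ it admits initial data in every genus and at every isoperimetric ratio. Near the minimal energy we can also identify the limit.

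\begin{corollary}\label{cor:min}
Let $g\ge0$ and $\sigma\in(0,1)$.
\begin{enumerate}[(i)]
\item If $c_0=0$ and $g\ge1$, then $\min\{\Omega,\Theta_g\}=\min\{8\pi,\eta_0+\beta_g-4\pi\}$.
\item There is $c_*=c_*(g,A_0,V_0)>0$ such that $\eta_g<\min\{\Omega,\Theta_g\}$ whenever $|c_0|<c_*$.
\item Whenever $\eta_g<\min\{\Omega,\Theta_g\}$, there is $\varepsilon>0$ such that every Helfrich flow starting in $\Su_g$ with energy less than $\eta_g+\varepsilon$ converges to a minimizer of $\He_{c_0}$ in $\Su_g$.
\end{enumerate}
\end{corollary}

For example, let $c_0=0$, $g=1$ and $\sigma\ge9/(4\sqrt2\pi)$. The minimizers are M\"obius images of the Clifford torus \cite{MN}, and area and volume determine such an image up to congruence \cite{YC,MM,BY}. So a toroidal vesicle regains its original shape after any deformation of sufficiently small energy that preserves area and volume.

The proof of case (b) also applies without constraints.

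\begin{corollary}\label{cor:willmore}
The Willmore flow of a centrally symmetric closed connected embedded surface of any genus with $\W\le8\pi$ exists for all time and converges smoothly, after reparametrization, to a Willmore surface.
\end{corollary}

The explicit form of \eqref{threshold} comes from the following inequality. It joins Willmore's bound $4\pi$ at $\sigma=1$ to the Li--Yau bound $8\pi$ at $\sigma=0$.

\begin{theorem}\label{thm:ineq}
Let $S=\partial E\subset\R^3$ be a closed connected embedded surface, with $E$ bounded, and let $\sigma(S)=36\pi\V(S)^2/\A(S)^3$. Then
\begin{equation}\label{ineq}
\W(S)\ge8\pi-4\pi\,\sigma(S)^{1/3},
\end{equation}
with equality exactly for round spheres. More generally, for every $c\in\R$,
\begin{equation}\label{ineqc}
\He_c(S)+\frac{2c}{\A(S)}\int_S\int_E\frac{\mathrm dx}{|x-p|^2}\dd\mu(p)\ge8\pi-4\pi\,\sigma(S)^{1/3}.
\end{equation}
\end{theorem}

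We do not claim that the exponent $1/3$ or the number $\sigma_0$ is optimal. For $c_0=0$, Theorem \ref{thm:alt} gives the threshold $8\pi$ in every genus as soon as $\eta_0\ge12\pi-2\pi^2$. The numerical energies of axisymmetric vesicles in \cite{SBL} suggest that this holds for all $\sigma\le1/2$, which would include red blood cells. We prove it only for $\sigma\le\sigma_0$. We also do not decide whether handles actually collapse at energies between $\Theta_g$ and $\Omega$.

\subsection{Relation to previous works}
The closest earlier work is that of Rupp, Scharrer and Schlierf \cite{RSS}. They prove convergence of \eqref{flow} for spheres and for tori of revolution, assuming $\He_{c_0}(f_0)\le\Omega$ and
\begin{equation}\label{old}
\sqrt{\He_{c_0}(f_0)}\le\sqrt{4\pi/\sigma}-\tfrac12c_0\sqrt{A_0}.
\end{equation}
They name the missing classification in higher genus as the obstacle to going further. Theorem \ref{thm:alt} contains both of their convergence theorems and does not require \eqref{old}. Dropping \eqref{old} matters in positive genus: for $c_0=0$ and $\sigma>2/\pi$, no such surface satisfies it. We use the local parabolic theory of \cite{RSS} as it stands.

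The flows with prescribed volume \cite{Ru23} or isoperimetric ratio \cite{Ru24} were shown by Rupp to converge for spheres. For the Willmore flow in positive genus, convergence is known near local minimizers \cite{CFS}, for tori of revolution with $\W\le8\pi$ \cite{DMSS}, and for Hopf tori in the three-sphere \cite{AJ}. We know of no earlier theorem for any of these flows that gives convergence in positive genus from an explicit energy bound alone.

Inequality \eqref{ineq} has predecessors at both ends of its range. Schygulla \cite{Schy} showed that for $c_0=0$ one has $\eta_0\to8\pi$ as $\sigma\to0$. Blatt \cite{Bl} proved $8\pi-\W\le C\sigma^{1/2}$, which has the better order as $\sigma\to0$, but his constant is not sharp. Near the round sphere, R\"oger and Sch\"atzle \cite{RoS} bounded $1-\sigma$ by a multiple of $\W-4\pi$. Signed counts of pairs of intersection points with lines, which we use, go back to the isoperimetric inequality of Banchoff and Pohl \cite{BP}. For another recent use of integral geometry in a sharp mean curvature estimate, see Topping \cite{To}.

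\subsection{New challenges and strategy of the proofs}
A singularity produces a complete Willmore surface as its blow-up. In positive genus such surfaces exist at the relevant energies, the inverted Clifford torus being one. So the blow-up alone gives no contradiction, and we examine the rest of the surface. We cut out the blow-up and glue in a disk, in the manner of \cite{Si,BK}. This saves at least $2\pi^2-4\pi$ of energy and hardly changes area and volume. Theorem \ref{thm:ineq}, proved in Section \ref{sec:ineq}, bounds the energy of what remains from below.

Two steps require the constraints to be uniformly independent: estimating the Lagrange multipliers without \eqref{old}, and restoring area and volume after the surgery. We obtain this in Section \ref{sec:mult} from the Alexandrov theorem for sets of finite perimeter \cite{DM}. Sections \ref{sec:blow} and \ref{sec:conv} contain the blow-up, the surgery and the proofs of the convergence results.

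\section{Geometric preliminaries}

\subsection{Basic definitions}
A closed embedded surface $S$ is always smooth and connected. We write $E$ for the open region it encloses, $n$ for the outer unit normal and $A$ for the second fundamental form. The first variations along a vector field $X$ on $\R^3$ are
\[
\delta\A(X)=\int_S\operatorname{div}_SX\dd\mu=\int_SH\langle X,n\rangle\dd\mu,\qquad
\delta\V(X)=\int_E\operatorname{div}X\dd x .
\]
We use Simon's estimates \cite{Si},
\begin{equation}\label{simon}
\mu(B_\rho(x))\le C\rho^2\W(S),\qquad \operatorname{diam}S\le C\sqrt{\A(S)\W(S)},
\end{equation}
and the triangle inequality
\begin{equation}\label{tri}
\big|\sqrt{\W(S)}-\sqrt{\He_{c_0}(S)}\big|\le\tfrac12|c_0|\sqrt{\A(S)}.
\end{equation}

\subsection{The monotonicity identity}
For distinct $x,y\in S$ put
\[
k(x,y)=k_S(x,y):=\frac{2\langle x-y,n(x)\rangle}{|x-y|^2}.
\]
This function is bounded. For $c\in\R$ and $p\in S$ let
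\[
\Li_c(S,p):=\He_c(S)+2c\int_E\frac{\mathrm dx}{|x-p|^2}=\He_c(S)+c\int_Sk(x,p)\dd\mu(x),
\]
where the second equality is the divergence theorem. We recall the monotonicity identity of \cite{Si,RS} in the form we need.

\begin{lemma}
For $p\in S$, $c\in\R$ and almost every $\rho>0$,
\begin{gather}
\int_S\Big(\frac{H(x)-c}2-k(x,p)\Big)^2\dd\mu(x)=\Li_c(S,p)-4\pi,\label{LY}\\
\frac{4\mu(B_\rho(p))}{\rho^2}+\frac14\int_{B_\rho(p)}(H-c)^2\dd\mu\le\Li_c(S,p)+8\pi|c|\rho+\frac2{\rho^2}\int_{B_\rho(p)}H\langle x-p,n\rangle\dd\mu.\label{mono}
\end{gather}
In particular $\Li_c(S,p)\ge4\pi$.
\end{lemma}

\begin{proof}
Let $p=0$ and $k=k(\cdot,0)$. The field $X=x/\max\{|x|,\rho\}^2$ has tangential divergence $2/\rho^2$ inside $B_\rho$ and $k^2/2$ outside. The first variation formula gives
\[
\frac{4\mu(B_\rho)}{\rho^2}=\int_{S\setminus B_\rho}(Hk-k^2)\dd\mu+\frac2{\rho^2}\int_{B_\rho}H\langle x,n\rangle\dd\mu .
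\]
Moreover
\[
Hk-k^2=\tfrac14(H-c)^2+ck-\big(\tfrac12(H-c)-k\big)^2 .
\]
Letting $\rho\to0$ proves \eqref{LY}. For \eqref{mono}, drop the last square and note that
\[
\int_{S\cap B_\rho}k\dd\mu=2\int_{E\cap B_\rho}|x|^{-2}\dd x-\frac2\rho\operatorname{area}(E\cap\partial B_\rho)
\]
is a difference of two numbers in $[0,8\pi\rho]$.
\end{proof}

The definition of $\Omega$ enters our arguments through the next lemma.

\begin{lemma}[{\cite[Lemma 2.7]{RSS}}]\label{lem:Omega}
There is $c\in\{0,c_0\}$, depending only on $A_0,V_0,c_0$, with the following property. If $S\in\Su_g$ for some $g$, and $\He_{c_0}(S)\le\Omega-\delta$ with $\delta>0$, then $\Li_c(S,p)\le8\pi-\delta$ for all $p\in S$.
\end{lemma}

\subsection{The area and volume preserving Helfrich flow}
Along \eqref{flow} one has
\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}\He_{c_0}(f)=-\frac12\int_\Sigma|\partial_tf|^2\dd\mu .
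\end{equation}
Put
\[
\Lambda:=\lambda_1^2+|\lambda_2|^{4/3}+c_0^4,\qquad \kappa(S,\rho):=\sup_{x\in\R^3}\int_{S\cap B_\rho(x)}|A|^2\dd\mu ,
\]
and abbreviate $\kappa(t,\rho)=\kappa(f(t,\Sigma),\rho)$. The following statements are Propositions 2.9, 5.2, 5.3 and Lemmas 6.1, 6.2 of \cite{RSS}. They are stated there for every genus and without \eqref{old}.

\begin{proposition}\label{prop:RSS}
There are universal constants $\bar\varepsilon,\bar\delta,C_m>0$ and $\hat c\in(0,1)$ with the following properties. Let $f$ be a maximal Helfrich flow starting at an embedding with $\He_{c_0}<\Omega$.
\begin{enumerate}[(i)]
\item Every $f(t)$ is an embedding.
\item Suppose that $\kappa(t_0,\rho)\le\varepsilon<\bar\varepsilon$ and $\int_{t_0}^{\min\{T,t_0+\rho^4\}}\Lambda\dd t\le\bar\delta$. Then $T>t_0+\hat c\rho^4$, and for $t_0<t\le t_0+\hat c\rho^4$ and $m\ge0$,
\[
\kappa(t,\rho)\le\varepsilon/\hat c,\qquad\|\nabla^mA\|_{L^\infty}\le C_m(t-t_0)^{-(m+1)/4}.
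\]
\item Suppose that for some $t_j\to T$ the maps $f(t_j)$ converge smoothly, after translations and orientation preserving reparametrizations, to an equilibrium with nonconstant $H$. Then $T=\infty$, and $f(t)$ converges smoothly to an equilibrium after orientation preserving reparametrization.
\item If an equilibrium has nonconstant $H$, then all equilibria with the same area and volume that are sufficiently close to it in $W^{4,2}$ have the same energy.
\end{enumerate}
\end{proposition}

Statement (iv) is the constrained {\L}ojasiewicz--Simon inequality, evaluated at a critical point. Since $\sigma<1$, Alexandrov's theorem shows that $H$ is nonconstant on every surface in $\Su_g$.

\section{A reverse isoperimetric inequality}\label{sec:ineq}

In this section $S=\partial E$ is any closed embedded surface. We write $\A=\A(S)$ and $\V=\V(S)$, and define $a>0$ by $\V=\frac43\pi a^3$. Then $4\pi a^2=\sigma(S)^{1/3}\A$. For distinct $x,y,z\in S$ set
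\[
u(x;y,z):=k(x,y)-k(x,z),\qquad Q(z):=\int_S\int_Su(x;y,z)\,u(y;x,z)\dd\mu(x)\dd\mu(y).
\]
We bound $Q$ from above by the energy and from below by the isoperimetric deficit. Let $\bar\Li$ be the mean value of $\Li_c(S,\cdot)$ over $S$. This is the left side of \eqref{ineqc}.

\begin{lemma}\label{lem:upper}
$\int_SQ\dd\mu\le\A^2(\bar\Li-4\pi)$.
\end{lemma}

\begin{proof}
For fixed $x$ and any number $b$,
\[
\iint u(x;y,z)^2\dd\mu(y)\dd\mu(z)\le2\A\int(k(x,y)-b)^2\dd\mu(y).
\]
Take $b=(H(x)-c)/2$, integrate in $x$, and use \eqref{LY}. This gives
\[
\iiint u^2\le2\A^2(\bar\Li-4\pi).
\]
By cyclic symmetry, and since $u(y;z,x)=-u(y;x,z)$,
\[
0\le\iiint\big(u(x;y,z)+u(y;z,x)+u(z;x,y)\big)^2=3\iiint u^2-6\int_SQ\dd\mu .
\]
The two inequalities prove the lemma.
\end{proof}

For the lower bound we use two classical formulas of integral geometry, cf.\ \cite{Sa}. Describe an oriented line $\ell$ by its direction $e\in\mathbb S^2$ and its foot point in $e^\perp$. Let $\mathrm d\ell$ be $(2\pi)^{-1}$ times the product of the two area measures. For a properly embedded surface $M$ with unit normal $n$,
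\begin{align}
\int\sum_{\xi\in\ell\cap M}\varphi(\xi)\dd\ell&=\int_M\varphi\dd\mu,\label{cr1}\\
\int\sum_{\substack{\xi,\zeta\in\ell\cap M\\ \xi\ne\zeta}}\psi(\xi,\zeta)\dd\ell&=\frac1{4\pi}\int_M\int_M\psi(\xi,\zeta)\,|k_M(\xi,\zeta)k_M(\zeta,\xi)|\dd\mu(\xi)\dd\mu(\zeta),\label{cr2}
\end{align}
whenever the right sides converge absolutely. Both follow from the area formula. For fixed $e$, the foot point has area element $|\langle e,n(\xi)\rangle|\dd\mu(\xi)$, and $\int_{\mathbb S^2}|\langle e,n\rangle|\dd e=2\pi$. For fixed $\xi$, each of the two directions $e=\pm(\zeta-\xi)/|\zeta-\xi|$ has area element $|\langle e,n(\zeta)\rangle||\zeta-\xi|^{-2}\dd\mu(\zeta)$.

\begin{lemma}\label{lem:lower}
For $z\in S$, let $\theta_z(r)\in[0,1]$ be the fraction of the area of $\partial B_r(z)$ that lies in $E$. Then
\[
\frac{Q(z)}{4\pi}\ \ge\ \A-16\pi\int_0^\infty\theta_z(1-\theta_z)\,r\dd r\ \ge\ \A-4\pi a^2 .
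\]
\end{lemma}

\begin{proof}
Assume $z=0$ and write $\theta=\theta_z$. The inversion $I(x)=x/|x|^2$ turns circles through $z$ into lines. Let
\[
M=I(S\setminus\{0\}),\qquad D=I(E),\qquad w(\xi)=|\xi|^{-2}.
\]
Give $M=\partial D$ the normal pointing out of $D$. The set $D$ has positive distance from the origin, and $M$ lies within bounded distance of a plane.

\textbf{Step 1: $Q$ as an integral over lines.}
We have $\log|I(x)-I(y)|=\log|x-y|-\log|x|-\log|y|$. Hence $u(x;y,0)$ is the derivative of $2\log|I(x)-I(y)|$ with respect to $x$ in the direction $n(x)$. Put $\xi=I(x)$ and $\zeta=I(y)$. Since $I$ is conformal with factor $|x|^{-2}$,
\[
u(x;y,0)=|x|^{-2}k_M(\xi,\zeta),\qquad\mathrm d\mu_S(x)=|x|^4\dd\mu_M(\xi).
\]
As $|x|^2=w(\xi)$, it follows that
\[
\A=\int_Mw^2\dd\mu,\qquad Q(0)=\int_M\int_Mw(\xi)w(\zeta)\,k_M(\xi,\zeta)k_M(\zeta,\xi)\dd\mu(\xi)\dd\mu(\zeta).
\]
The last integral converges absolutely because $u$ is bounded.

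Almost every line meets $M$ transversally in finitely many points $\xi_i$. Put $w_i=w(\xi_i)$ and $\epsilon_i=\operatorname{sign}\langle e,n(\xi_i)\rangle$. The product $k_M(\xi_i,\xi_j)k_M(\xi_j,\xi_i)$ has sign $-\epsilon_i\epsilon_j$. With $F(\ell):=\sum_i\epsilon_iw_i$, formulas \eqref{cr2} and \eqref{cr1} give
\begin{equation}\label{QF}
\frac{Q(0)}{4\pi}=-\int\sum_{i\ne j}\epsilon_i\epsilon_jw_iw_j\dd\ell=\int\Big(\sum_iw_i^2-F^2\Big)\dd\ell=\A-\int F^2\dd\ell .
\end{equation}

\textbf{Step 2: an estimate on each line.}
The line leaves $D$ where $\epsilon_i=1$ and enters it where $\epsilon_i=-1$. Since $w$ vanishes at infinity, $F(\ell)=\int_{\ell\cap D}\partial_ew\dd s$.

Let $d=\operatorname{dist}(0,\ell)$. For $R>d$ the line enters $B_R$ at a point $\xi^-(R)$ and leaves it at a point $\xi^+(R)$. Thus
\[
F(\ell)=\int_d^\infty\big(\chi_D(\xi^-(R))-\chi_D(\xi^+(R))\big)\,2R^{-3}\dd R .
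\]
Let $\Delta_\ell$ be the set of $R>d$ for which exactly one of the points $\xi^\pm(R)$ lies in $D$. Let $J=\{R^{-2}:R\in\Delta_\ell\}$. Then $|F(\ell)|\le|J|$. Among subsets of $(0,\infty)$ of given measure, an interval starting at $0$ minimizes $\int2t\dd t$. Therefore
\begin{equation}\label{line}
F(\ell)^2\le|J|^2\le\int_J2t\dd t=\int_{\Delta_\ell}4R^{-5}\dd R .
\end{equation}

\textbf{Step 3: integration.}
The set $D$ occupies the fraction $\theta(1/R)$ of $\partial B_R$, and $k_{\partial B_R}\equiv1/R$. Apply \eqref{cr2} to this sphere with $\psi(\xi,\zeta)=\chi_D(\xi)(1-\chi_D(\zeta))$. It shows that the lines with $R\in\Delta_\ell$ have measure
\[
4\pi R^2\,\theta(1/R)\big(1-\theta(1/R)\big).
\]
Integrating \eqref{line} and substituting $r=1/R$ yields
\[
\int F^2\dd\ell\le16\pi\int_0^\infty\theta(1-\theta)\,r\dd r .
\]
Together with \eqref{QF}, this is the first inequality.

For the second, use $\theta(1-\theta)\le\theta s+\frac14(1-s)_+^2$ with $s=r/(2a)$. Since $\V=4\pi\int_0^\infty\theta r^2\dd r$,
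\[
16\pi\int_0^\infty\theta(1-\theta)\,r\dd r\le\frac{2\V}a+4\pi\int_0^{2a}\Big(1-\frac r{2a}\Big)^2r\dd r=\frac{8\pi a^2}3+\frac{4\pi a^2}3=4\pi a^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Lemmas \ref{lem:upper} and \ref{lem:lower} give $4\pi\A(\A-4\pi a^2)\le\A^2(\bar\Li-4\pi)$. This is \eqref{ineqc}, and $c=0$ gives \eqref{ineq}.

Round spheres give equality in \eqref{ineq}. Conversely, suppose that equality holds. Then for almost every $z$ the last estimate in Lemma \ref{lem:lower} is an equality, so $\theta_z(r)=0$ for almost every $r>2a$. Hence $\operatorname{diam}E\le2a$. Since $E$ has the volume of a ball of radius $a$, the equality case of the isodiametric inequality shows that $E$ is a ball.
\end{proof}

\section{A priori control of the Lagrange multipliers}\label{sec:mult}

Fix $g\ge0$ and $\delta>0$, and let
\[
\K:=\{S\in\Su_g:\He_{c_0}(S)\le\Omega-\delta\}.
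\]
By \eqref{tri}, the Gauss--Bonnet theorem and \eqref{simon}, the quantities $\W$, $\int|A|^2\dd\mu$ and $\operatorname{diam}$ are bounded on $\K$. From now on, constants $C$ may depend on $A_0,V_0,c_0,g,\delta$.

\begin{lemma}\label{lem:indep}
Let $S_j\in\K$ with $0\in S_j$. After passing to a subsequence, the following holds.
\begin{enumerate}[(i)]
\item The area measures converge to a measure whose density is less than $2$ at every point.
\item There are $X_1,X_2\in C_c^\infty(\R^3;\R^3)$ such that
\[
\begin{pmatrix}\delta\A_{S_j}(X_1)&\delta\A_{S_j}(X_2)\\ \delta\V_{S_j}(X_1)&\delta\V_{S_j}(X_2)\end{pmatrix}\longrightarrow\begin{pmatrix}1&0\\0&1\end{pmatrix}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Hutchinson's compactness theorem \cite[Theorem 3.1]{Hu}, a subsequence converges to an oriented integral varifold. Let $\mu$ be its weight measure. Its mean curvature vector $\vec H$ lies in $L^2(\mu)$. We may also assume that $\chi_{E_j}\to\chi_E$ in $L^1$, where $|E|=V_0$, and that $S_j$ converges in Hausdorff distance to a compact connected set.

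This set is $\operatorname{spt}\mu$. Indeed, by Simon's monotonicity inequality \cite[(1.3)]{Si}, a definite amount of $\W(S_j)$ concentrates at each of its points outside $\operatorname{spt}\mu$. There are thus only finitely many such points. They would be isolated, which contradicts connectedness.

Let $p\in\operatorname{spt}\mu$ and choose $p_j\in S_j$ with $p_j\to p$. Apply \eqref{mono} and Lemma \ref{lem:Omega} at $p_j$. The $L^2$-bound on $H$ lets us pass to the limit for almost every $\rho$, and we obtain
\[
\frac{4\mu(B_\rho(p))}{\rho^2}\le8\pi-\delta+8\pi|c|\rho+\frac2\rho\,\mu(B_\rho(p))^{1/2}\|\vec H\|_{L^2(B_\rho(p))}.
\]
By \eqref{simon}, the last term tends to zero with $\rho$. This proves (i).

In particular, the varifold has multiplicity one almost everywhere. Its associated current is the boundary of $E$, so $\mu$ is the perimeter measure of $E$. The functionals $\delta\A_{S_j}$ and $\delta\V_{S_j}$ therefore converge pointwise to the first variations of the perimeter and the volume of $E$.

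Suppose that these two limits are linearly dependent. The second is nonzero, so $E$ is a critical point of the perimeter at fixed volume. By Delgadino and Maggi \cite[Theorem 1]{DM}, every such set of finite perimeter and finite volume is a finite union of disjoint open balls of equal radius. The set $E$ has perimeter $A_0$ and volume $V_0$, and $\sigma<1$, so there are at least two balls. Two of them touch, since $\operatorname{spt}\mu$ is connected. This contradicts (i). Hence the limits are independent, which gives (ii).
\end{proof}

By (i), an immersion that is a smooth limit of surfaces in $\K$ is an embedding.

\begin{proposition}\label{prop:mult}
For $S\in\K$ and $\lambda_1,\lambda_2\in\R$, let $G=2\nabla\He_{c_0}+\lambda_1\nabla\A+\lambda_2\nabla\V$ on $S$. Then
\[
|\lambda_1|+|\lambda_2|\le C\big(1+\|G\|_{L^2(S)}\big).
\]
Consequently, a Helfrich flow in $\K$ satisfies
\begin{equation}\label{Lambda}
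\int_s^t\Lambda\dd\tau\le C\big(t-s+\He_{c_0}(f(s))-\He_{c_0}(f(t))\big)\qquad\text{for }0\le s\le t<T.
\end{equation}
\end{proposition}

\begin{proof}
Under the deformation $\mathrm{id}+sX$, the derivative of $H$ at $s=0$ is bounded by $C(|DX||A|+|D^2X|)$. The derivative of the area element is bounded by $C|DX|\dd\mu$. Hence
\begin{equation}\label{dH}
|\delta\He_{c_0}(X)|\le C\|X\|_{C^2}\int_S(1+|A|^2)\dd\mu .
\end{equation}
Suppose that the first claim fails along a sequence $S_j$, with constants tending to infinity. Translate so that $0\in S_j$, and take $X_1,X_2$ from Lemma \ref{lem:indep}. For $i=1,2$,
\[
\lambda_1\,\delta\A(X_i)+\lambda_2\,\delta\V(X_i)=\int_{S_j}\langle G,X_i\rangle\dd\mu-2\,\delta\He_{c_0}(X_i).
\]
The matrix of this system tends to the identity, and the right side is at most $C(1+\|G\|_{L^2})$ in absolute value. This is a contradiction.

Along the flow $G=-\partial_tf$, so $\Lambda\le C(1+\|\partial_tf\|_{L^2}^2)$. Now \eqref{Lambda} follows from \eqref{diss}.
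\end{proof}

\section{Construction of a blow-up}\label{sec:blow}

We say that closed embedded surfaces $S_j$ have a \emph{bubble} at $(p_j,\rho_j)$ if $p_j\in S_j$, $\rho_j\to0$, and $\hat S_j:=\rho_j^{-1}(S_j-p_j)$ converges smoothly on compact sets to a proper Willmore immersion with $A\not\equiv0$. Convergence is meant as in \cite[Theorem 4.2]{KS01}: the whole part of $\hat S_j$ in any fixed ball is a normal graph over the limit, and the graph function tends smoothly to zero.

\subsection{Existence of a bubble}

\begin{lemma}\label{lem:crit}
Let $S_j\in\K$ and $\rho_j\to0$, and let $G_j$ be as in Proposition \ref{prop:mult}, with multipliers $\lambda_1^j,\lambda_2^j$. Suppose that
\[
\sup_j\rho_j^{m+1}\|\nabla^mA\|_{L^\infty(S_j)}<\infty\ \text{ for all }m,\qquad\rho_j^2\|G_j\|_{L^2}\to0,\qquad\inf_j\kappa(S_j,3\rho_j)>0 .
\]
Then a subsequence has a bubble at $(p_j,\rho_j)$ for suitable points $p_j$.
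\end{lemma}

\begin{proof}
Choose $p_j\in S_j$ such that $\int_{B_{6\rho_j}(p_j)}|A|^2\dd\mu$ stays away from zero. The surfaces $\hat S_j$ have locally bounded area by \eqref{simon}, and all $\nabla^mA$ are bounded on them. By \cite[Theorem 4.2]{KS01}, a subsequence converges to a proper immersion with $A\not\equiv0$.

Up to sign, the normal component of $G_j$ is
\[
\Delta H+|A^0|^2H+c_0\big(\tfrac12H^2-|A^0|^2\big)-\big(\lambda_1^j+\tfrac12c_0^2\big)H-\lambda_2^j ,
\]
where $A^0$ is the trace-free part of $A$. By scaling, the $L^2$-norm of $\Delta H+|A^0|^2H$ on $\hat S_j\cap B_R$ is at most
\[
\rho_j^2\|G_j\|_{L^2}+C(R)\big(\rho_j+\rho_j^2|\lambda_1^j|+\rho_j^3|\lambda_2^j|\big).
\]
This tends to zero by Proposition \ref{prop:mult}. So the limit is a Willmore immersion.
\end{proof}

\begin{proposition}\label{prop:dich}
Let $f$ be a maximal Helfrich flow starting in $\K$. Either $f$ is convergent, or the surfaces $f(s_j,\Sigma)$ have a bubble for some times $s_j\to T$.
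\end{proposition}

\begin{proof}
The flow stays in $\K$ by Proposition \ref{prop:RSS}(i), and its energy has a limit as $t\to T$. By \eqref{Lambda}, there are $t_*<T$ and $\rho_*>0$ such that the integral hypothesis of Proposition \ref{prop:RSS}(ii) holds for all $t_0\ge t_*$ and $\rho\le\rho_*$. Fix $0<\varepsilon<\min\{\bar\varepsilon,1\}$.

\textbf{Case 1: for some $\rho\le\rho_*$, we have $\kappa(t,\rho)\le\varepsilon$ on $[t_*,T)$.}
By Proposition \ref{prop:RSS}(ii), $T=\infty$ and every $\nabla^mA$ is uniformly bounded. By \eqref{diss}, there are $t_j\to\infty$ with $\|\partial_tf(t_j)\|_{L^2}\to0$. The multipliers at these times are bounded by Proposition \ref{prop:mult}, and so are the diameters. By \cite[Theorem 4.2]{KS01}, a subsequence of $f(t_j)$ converges smoothly to an equilibrium after translations and reparametrizations. Passing to a further subsequence and composing with a fixed diffeomorphism, we may assume that the reparametrizations preserve orientation.

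The limit is embedded by Lemma \ref{lem:indep}(i), so its mean curvature is nonconstant. By Proposition \ref{prop:RSS}(iii) the whole flow converges, and its limit is embedded for the same reason.

\textbf{Case 2: there is no such $\rho$.}
Take $\rho_j\to0$ and put
\[
t_j:=\inf\{t\ge t_*:\kappa(t,\rho_j)>\varepsilon\},\qquad I_j:=[t_j-\tfrac12\hat c\rho_j^4,\ t_j).
\]
Since $f$ is smooth on compact time intervals, $t_j\to T$. For large $j$ we apply Proposition \ref{prop:RSS}(ii) at time $t_j-\hat c\rho_j^4$. It gives $\|\nabla^mA\|_{L^\infty}\le C(m)\rho_j^{-m-1}$ on $I_j$.

We claim that $\kappa(s,\rho_j)>\hat c\varepsilon$ for all $s\in I_j$. Otherwise the same statement, applied at time $s$, would give $\kappa(t,\rho_j)\le\varepsilon$ up to time $t_j+\frac12\hat c\rho_j^4$. This contradicts the definition of $t_j$.

Finally, $\int_{I_j}\|\partial_tf\|_{L^2}^2\dd t\to0$ by \eqref{diss}. So there are $s_j\in I_j$ with $\rho_j^2\|\partial_tf(s_j)\|_{L^2}\to0$, and Lemma \ref{lem:crit} applies.
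\end{proof}

\subsection{Removal of a bubble}
We use two facts from \cite[Section 4 and Appendix A]{KS04}, in the form in which they are applied in \cite[proof of Lemma 7.4]{RSS}. Both concern proper immersions with quadratic area growth and $\int|A|^2\dd\mu<\infty$.
\begin{itemize}
\item Each noncompact component has density at least $1$ at infinity.
\item Suppose that the immersion is noncompact and Willmore, with density less than $2$ at infinity. Invert it in a point off the surface and take the closure. The result is a smooth closed Willmore surface whose energy is larger by $4\pi$.
\end{itemize}

\begin{proposition}\label{prop:surgery}
Let $S_j$ be closed embedded surfaces of genus $g$ and area $A_0$ with bounded Willmore energy. Suppose that they have a bubble at $(p_j,\rho_j)$, and that $\Li_c(S_j,p_j)\le8\pi-\delta$ for some fixed $c\in\R$.
\begin{enumerate}[(i)]
\item The limit is a connected embedded surface $\hat S$ with one planar end. Its genus $h$ satisfies $1\le h\le g$, and $\W(\hat S)\ge\beta_h-4\pi\ge2\pi^2-4\pi$.
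\item If $R_j\to\infty$ sufficiently slowly, there are closed embedded surfaces $S_j'$ of genus $g-h$ with
\[
\He_{c_0}(S_j')=\He_{c_0}(S_j)-\W(\hat S)+o(1).
\]
The surfaces $S_j$ and $S_j'$, and the regions they enclose, agree outside $B_{3R_j\rho_j}(p_j)$. The radius of this ball tends to zero, and so does the area of either surface inside it.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The limit has quadratic area growth by \eqref{simon}. It has $\int|A|^2\dd\hat\mu<\infty$ by the Gauss--Bonnet theorem on $S_j$. It has no compact component, because $\hat S_j$ is connected and its area tends to infinity.

Apply \eqref{mono} with $\rho=R\rho_j$ and let $j\to\infty$. For almost every $R$,
\[
\frac{4\hat\mu(B_R)}{R^2}+\frac14\int_{B_R}H^2\dd\hat\mu\le8\pi-\delta+\frac2{R^2}\int_{B_R}|H||x|\dd\hat\mu .
\]
The last term tends to zero as $R\to\infty$: split the integral at a large fixed radius and use the Cauchy--Schwarz inequality outside it. Thus the density $\vartheta$ at infinity satisfies
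\[
4\pi\vartheta+\W(\hat S)\le8\pi-\delta .
\]
By the first fact above, $\hat S$ is connected and $\W(\hat S)<4\pi$. By the second, it inverts to a smooth closed Willmore surface $\bar S$ with $\W(\bar S)=\W(\hat S)+4\pi<8\pi$. This surface is embedded by the Li--Yau inequality. Let $h$ be its genus.

If $h=0$, then $\bar S$ is a round sphere by Bryant's theorem \cite{Br}. Then $\hat S$ is a plane, contrary to $A\not\equiv0$. So $h\ge1$, and $\W(\bar S)\ge\beta_h\ge2\pi^2$ by \cite{MN}. The bound $h\le g$ will follow from the construction in (ii).

(ii) Near the center of inversion, $\bar S$ is the graph of a smooth function that vanishes to second order. Invert back and rotate the coordinates $x=(y,x_3)$. Outside a compact set, $\hat S$ is then a graph $x_3=v(y)$ with
\begin{equation}\label{end}
|v|+|y||Dv|+|y|^2|D^2v|\le C .
\end{equation}
Fix a large $R$ and let $Z_R=\{|y|<2R,\ |x_3|<R\}\subset B_{3R}$. For large $j$, the piece $\hat S_j\cap Z_R$ is a connected surface of genus $h$ with one boundary circle. Over $R\le|y|<2R$ it is the graph of a function $v_j$, and $v_j\to v$ smoothly.

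Choose a smooth $\phi\colon\R\to[0,1]$ with $\phi=0$ on $(-\infty,\frac54]$ and $\phi=1$ on $[\frac74,\infty)$. Replace $\hat S_j\cap Z_R$ by the graph of $\phi(|y|/R)v_j(y)$ over $|y|<2R$. The result is a smooth connected embedded surface of genus $g-h$. The enclosed region changes only inside $Z_R$.

By \eqref{end}, for large $j$ the new disk has area at most $CR^2$ and $\int|A|^2\dd\mu\le CR^{-2}$. After scaling back, the old and the new piece both have area $O(R^2\rho_j^2)$. On these pieces, the terms of the energy that contain $c_0$ therefore tend to zero. For fixed $R$, the new surface $S_{j,R}'$ satisfies
\[
\limsup_{j\to\infty}\big|\He_{c_0}(S_{j,R}')-\He_{c_0}(S_j)+\W(\hat S)\big|\le\W(\hat S\setminus Z_R)+CR^{-2}.
\]
The right side tends to zero as $R\to\infty$. A diagonal argument finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sym}
In Proposition \ref{prop:surgery}, suppose that all $S_j$ are invariant under $x\mapsto-x$, or that all are tori of revolution about a fixed axis. Then the surgery can be performed in two disjoint balls at once. It lowers the energy by $2\W(\hat S)+o(1)$, and $2\W(\hat S)\ge4\pi^2-8\pi>4\pi$.
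\end{lemma}

\begin{proof}
In the first case we claim that $|p_j|/\rho_j\to\infty$. Otherwise $-p_j/\rho_j\to q$ along a subsequence. Then $\hat S$ is invariant under $x\mapsto2q-x$, and the limit of the outer normals satisfies $n(2q-x)=-n(x)$. But $n$ tends to a constant at infinity by \eqref{end}. This proves the claim. By symmetry there is a congruent bubble at $p_j'=-p_j$.

In the second case, the distance from $p_j$ to the axis, divided by $\rho_j$, tends to infinity. Otherwise $\hat S$ would be a connected noncompact surface of revolution, and so would have genus zero. Let $p_j'$ be the image of $p_j$ under the rotation by $\pi$ about the axis.

In both cases $|p_j-p_j'|/\rho_j\to\infty$. So the two balls are disjoint if $R_j$ grows slowly enough.
\end{proof}

\section{Convergence in arbitrary genus}\label{sec:conv}

After a surgery, area and volume have to be restored. As in \cite{Schy,KMR}, we use ambient deformations.

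\begin{lemma}\label{lem:restore}
Let $S_j\in\K$ have a bubble, and let $S_j'$ be obtained from Proposition \ref{prop:surgery} or Lemma \ref{lem:sym}. Along a subsequence there are diffeomorphisms $\Phi_j$ of $\R^3$, tending smoothly to the identity, such that $S_j'':=\Phi_j(S_j')$ has area $A_0$, volume $V_0$ and energy $\He_{c_0}(S_j')+o(1)$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:surgery} applies by Lemma \ref{lem:Omega}. Translate so that $p_j=0$, and take $X_1,X_2$ from Lemma \ref{lem:indep}. For small $s\in\R^2$ put
\[
\Phi^s=\mathrm{id}+s_1X_1+s_2X_2,\qquad\Psi_j(s)=\big(\A(\Phi^s(S_j')),\V(\Phi^s(S_j'))\big).
\]
The surgery changes only sets of vanishing area and volume. Hence $\Psi_j(0)\to(A_0,V_0)$, and $D\Psi_j(0)$ tends to the identity. The second derivatives of $\Psi_j$ are uniformly bounded near $0$. By the inverse function theorem, there are $s^j\to0$ with $\Psi_j(s^j)=(A_0,V_0)$.

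The integrals $\int(1+|A|^2)\dd\mu$ are uniformly bounded on $\Phi^s(S_j')$ for small $s$. By \eqref{dH}, the map $\Phi_j:=\Phi^{s^j}$ changes the energy by $O(|s^j|)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:alt}]
Suppose that $\He_{c_0}(f_0)\le\Omega$ and that the flow is not convergent. Then $f_0$ is not an equilibrium, so $\He_{c_0}(f(t))<\He_{c_0}(f_0)$ for all $t>0$. For small $t>0$ the map $f(t)$ is still an embedding. From that time on, the flow lies in $\K$ for some $\delta>0$.

Proposition \ref{prop:dich} gives a bubble. Proposition \ref{prop:surgery} and Lemma \ref{lem:restore} then give (i) and (ii) of Theorem \ref{thm:alt}. In particular,
\[
\He_{c_0}(f_0)>\lim_{j\to\infty}\He_{c_0}(S_j)\ge\eta_{g-h}+\beta_h-4\pi\ge\Theta_g .
\]
This proves case (a).

In case (b) the symmetry is preserved along the flow, by uniqueness. Lemmas \ref{lem:sym} and \ref{lem:restore} produce a surface in $\Su_{g-2h}$ with $\He_{c_0}<\Omega-4\pi$. By Lemma \ref{lem:Omega} it has $\Li_c<4\pi$, which contradicts \eqref{LY}.

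To prove Theorem \ref{thm:main}, let $S\in\Su_l$ be a surface of any genus $l$ with $\He_{c_0}(S)=\Omega-\delta'$ and $\delta'>0$. Lemma \ref{lem:Omega} and \eqref{ineqc} give
\[
8\pi-4\pi\sigma^{1/3}\le8\pi-\delta'.
\]
Hence $\eta_l\ge\Omega-4\pi\sigma^{1/3}$ for every $l$, and
\[
\Theta_g\ge\Omega-4\pi\sigma^{1/3}+2\pi^2-4\pi=\Omega-4\pi\big(\sigma^{1/3}-\sigma_0^{1/3}\big).
\]
So \eqref{threshold} implies case (a), and Theorem \ref{thm:main} follows.

It remains to prove (iii). We have $\lim_j\He_{c_0}(S_j'')\le\Omega-(2\pi^2-4\pi)$, and
\[
2\pi^2-4\pi>8\pi-2\pi^2=4\pi\big(1-\sigma_0^{1/3}\big).
\]
Thus $S_j''$ satisfies \eqref{threshold} for large $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
(i) For $c_0=0$ and $1\le h<g$, we have $\eta_{g-h}+\beta_h-4\pi\ge4\pi^2-4\pi>8\pi$ by \cite{MN}.

(ii) Let $c_0=0$. Then $\eta_g<8\pi$, by Schygulla \cite{Schy} for $g=0$ and by Kusner and McGrath \cite{KM} in general. For $g\ge1$, Mondino and Scharrer \cite{MS} proved that $\eta_g<\eta_0+\beta_g-4\pi$. By (i), the claim holds at $c_0=0$. The numbers $\eta_l$ and $\Theta_g$ depend continuously on $c_0$ by \eqref{tri}, and $\Omega\to8\pi$ as $c_0\to0$.

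(iii) Flows with energy close to $\eta_g$ are convergent by Theorem \ref{thm:alt}. It therefore suffices to show the following: if $S_j\in\Su_g$ are equilibria with $\He_{c_0}(S_j)\to\eta_g$, then $\He_{c_0}(S_j)=\eta_g$ along a subsequence.

We may assume that $S_j\in\K$ for a fixed $\delta>0$. The multipliers are bounded by Proposition \ref{prop:mult}. Each $S_j$ is a stationary flow, and the integral hypothesis of Proposition \ref{prop:RSS}(ii) holds at all scales up to a uniform $\rho_*>0$. Fix $0<\varepsilon<\min\{\bar\varepsilon,1\}$ and put
\[
\rho_j:=\min\big\{\rho_*,\ \tfrac12\sup\{\rho:\kappa(S_j,\rho)\le\varepsilon\}\big\}.
\]
Then $\|\nabla^mA\|_{L^\infty(S_j)}\le C(m)\rho_j^{-m-1}$.

Suppose that $\rho_j\to0$ along a subsequence. Then $\kappa(S_j,3\rho_j)>\varepsilon$, and Lemma \ref{lem:crit} gives a bubble. Proposition \ref{prop:surgery} and Lemma \ref{lem:restore} yield $\eta_g\ge\Theta_g$, which is false.

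So the curvature bounds are uniform. After translations, a subsequence converges smoothly to an equilibrium of energy $\eta_g$, which is embedded by Lemma \ref{lem:indep}(i). Proposition \ref{prop:RSS}(iv) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:willmore}]
We may assume that the flow is not stationary and that the center of symmetry is the origin. After a short time $\W\le8\pi-\delta$. The surfaces stay embedded and centrally symmetric.

By \cite[Section 4]{KS01}, suitable rescalings at times $s_j\to T$ converge to a proper Willmore immersion with $A\not\equiv0$. If the flow does not exist globally and converge, this limit is noncompact by \cite{CFS}; see also \cite[Section 1.1]{BS}. The areas of the rescaled surfaces then tend to infinity. Hence the surfaces $f(s_j,\Sigma)$, dilated to area $A_0$, have a bubble.

Apply Lemma \ref{lem:sym} with $c=c_0=0$. It produces a closed surface with $\W<4\pi$, which is impossible.
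\end{proof}

\begin{thebibliography}{DMSS}

\bibitem[AJ]{AJ} M.~Ahmedou and R.~Jakob, \emph{Hopf reduction and multiplicity-resolved endpoints for the Willmore flow of Hopf tori}, arXiv:2609.26997.

\bibitem[BP]{BP} T.~Banchoff and W.~Pohl, \emph{A generalization of the isoperimetric inequality}, J. Differential Geom. 6 (1971), 175--192.

\bibitem[BK]{BK} M.~Bauer and E.~Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), 553--576.

\bibitem[Bl]{Bl} S.~Blatt, \emph{A reverse isoperimetric inequality and its application to the gradient flow of the Helfrich functional}, preprint, 2020.

\bibitem[BS]{BS} S.~Blatt and M.~Schlierf, \emph{A new localization approach for Willmore flows: asymptotic analysis for the Dirichlet problem}, arXiv:2610.26602.

\bibitem[BY]{BY} A.~Bostan and S.~Yurkevich, \emph{A hypergeometric proof that Iso is bijective}, Proc. Amer. Math. Soc. 150 (2022).

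\bibitem[Br]{Br} R.~Bryant, \emph{A duality theorem for Willmore surfaces}, J. Differential Geom. 20 (1984), 23--53.

\bibitem[Ca]{Ca} P.~Canham, \emph{The minimum energy of bending as a possible explanation of the biconcave shape of the human red blood cell}, J. Theor. Biol. 26 (1970), 61--81.

\bibitem[CFS]{CFS} R.~Chill, E.~Fa\v sangov\'a and R.~Sch\"atzle, \emph{Willmore blowups are never compact}, Duke Math. J. 147 (2009), 345--376.

\bibitem[DMSS]{DMSS} A.~Dall'Acqua, M.~M\"uller, R.~Sch\"atzle and A.~Spener, \emph{The Willmore flow of tori of revolution}, Anal. PDE 17 (2024), 3079--3124.

\bibitem[DM]{DM} M.~G.~Delgadino and F.~Maggi, \emph{Alexandrov's theorem revisited}, Anal. PDE 12 (2019), 1613--1642.

\bibitem[He]{He} W.~Helfrich, \emph{Elastic properties of lipid bilayers: theory and possible experiments}, Z. Naturforsch. C 28 (1973), 693--703.

\bibitem[Hu]{Hu} J.~E.~Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986), 45--71.

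\bibitem[KMR]{KMR} L.~G.~A.~Keller, A.~Mondino and T.~Rivi\`ere, \emph{Embedded surfaces of arbitrary genus minimizing the Willmore energy under isoperimetric constraint}, Arch. Ration. Mech. Anal. 212 (2014), 645--682.

\bibitem[KM]{KM} R.~Kusner and P.~McGrath, \emph{On the Canham problem: bending energy minimizers for any genus and isoperimetric ratio}, Arch. Ration. Mech. Anal. 247 (2023), Paper No. 10.

\bibitem[KS01]{KS01} E.~Kuwert and R.~Sch\"atzle, \emph{The Willmore flow with small initial energy}, J. Differential Geom. 57 (2001), 409--441.

\bibitem[KS02]{KS02} E.~Kuwert and R.~Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm. Anal. Geom. 10 (2002), 307--339.

\bibitem[KS04]{KS04} E.~Kuwert and R.~Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004), 315--357.

\bibitem[LY]{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

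\bibitem[MN]{MN} F.~C.~Marques and A.~Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014), 683--782.

\bibitem[MM]{MM} S.~Melczer and M.~Mezzarobba, \emph{Sequence positivity through numeric analytic continuation: uniqueness of the Canham model for biomembranes}, Comb. Theory 2 (2022).

\bibitem[MS]{MS} A.~Mondino and C.~Scharrer, \emph{A strict inequality for the minimization of the Willmore functional under isoperimetric constraint}, Adv. Calc. Var. 16 (2023), 529--540.

\bibitem[NY]{NY} T.~Nagasawa and T.~Yi, \emph{Local existence and uniqueness for the $n$-dimensional Helfrich flow as a projected gradient flow}, Hokkaido Math. J. 41 (2012), 209--226.

\bibitem[R\"oS]{RoS} M.~R\"oger and R.~Sch\"atzle, \emph{Control of the isoperimetric deficit by the Willmore deficit}, Analysis 32 (2012), 1--7.

\bibitem[Ru23]{Ru23} F.~Rupp, \emph{The volume-preserving Willmore flow}, Nonlinear Anal. 230 (2023), Paper No. 113220.

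\bibitem[Ru24]{Ru24} F.~Rupp, \emph{The Willmore flow with prescribed isoperimetric ratio}, Comm. Partial Differential Equations 49 (2024), 148--184.

\bibitem[RS]{RS} F.~Rupp and C.~Scharrer, \emph{Li--Yau inequalities for the Helfrich functional and applications}, Calc. Var. Partial Differential Equations 62 (2023), Paper No. 45.

\bibitem[RSS]{RSS} F.~Rupp, C.~Scharrer and M.~Schlierf, \emph{Gradient flow dynamics for cell membranes in the Canham--Helfrich model}, arXiv preprint, 2024.

\bibitem[Sa]{Sa} L.~A.~Santal\'o, \emph{Integral geometry and geometric probability}, Addison-Wesley, 1976.

\bibitem[Sch]{Sch} C.~Scharrer, \emph{Properties of surfaces with spontaneous curvature}, arXiv:2310.19935.

\bibitem[Schy]{Schy} J.~Schygulla, \emph{Willmore minimizers with prescribed isoperimetric ratio}, Arch. Ration. Mech. Anal. 203 (2012), 901--941.

\bibitem[SBL]{SBL} U.~Seifert, K.~Berndl and R.~Lipowsky, \emph{Shape transformations of vesicles: phase diagram for spontaneous-curvature and bilayer-coupling models}, Phys. Rev. A 44 (1991), 1182--1202.

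\bibitem[Si]{Si} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem[To]{To} P.~M.~Topping, \emph{Sharp diameter estimates via integral geometry}, arXiv:2610.34367.

\bibitem[YC]{YC} T.~Yu and J.~Chen, \emph{Uniqueness of Clifford torus with prescribed isoperimetric ratio}, Proc. Amer. Math. Soc. 150 (2022).

\end{thebibliography}
\end{document}
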